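\documentclass{amsart}
\usepackage[a4paper, margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\ch}{\underline{\mathrm{CH}}}
\newcommand{\ach}{\mathrm{CH}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Approximating intersection numbers in Chow rings of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We give a fully polynomial randomized approximation scheme for the degree of an arbitrary product of submodular classes in the Chow ring of an arbitrary matroid. The matroid is given by an independence oracle, and each class may be any positive combination of submodular functions with polynomially bounded integer values. The same holds for the augmented Chow ring. Special cases include the permanent, the number of common bases of two matroids, mixed volumes of generalized permutohedra, and the coefficients of the characteristic polynomial. The main step reads the Hodge index theorem for the direct sum $M\oplus U_{2,2}$ as a Poincar\'e inequality for a random walk on tropical curves.
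\end{abstract}

\maketitle

\section{Introduction}

The Chow ring $\ch(M)$ of a loopless matroid $M$ of rank $d+1$ on a ground set $E$ is generated by variables $x_F$ indexed by the nonempty proper flats, and carries a degree map $\deg\colon \ch^d(M)\to\mathbb{Q}$. Fix $e_0\in E$ and put $\alpha=\sum_{F\ni e_0}x_F$. A submodular function $z$ on the subsets of $E$, with $z(\emptyset)=0$, defines a class
\[ D(z)=\sum_F z(F)\,x_F-z(E)\,\alpha . \]
These are the nef classes of \cite{AHK}. The Hodge theory of matroids is applied by writing a combinatorial quantity as the degree of a product of such classes.

Although much is known about the structure of $\ch(M)$, explicit computations in it are difficult. Decompositions such as those of \cite{ssd} for deletions, or of Pielasa \cite{Pie} for direct sums, express it through the rings of smaller matroids, but they have exponentially many summands. Computing degrees exactly is $\#P$-hard \cite{Val}, so the most one can ask for is a \emph{fully polynomial randomized approximation scheme} (FPRAS). Such schemes are known for a few particular products. We recall three of them, in terms of the generators $y_e$ of the augmented Chow ring $\ach(M)$.

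\begin{prop}\label{known}
There is an FPRAS for each of the following numbers.
\begin{enumerate}
\item \cite{JSV} The permanent of a nonnegative matrix $(a_{ie})$. This is the degree of $\prod_i\sum_e a_{ie}y_e$ for a Boolean matroid.
\item \cite{ALOV} The number of bases of a matroid $M$ of rank $r$. This is the degree of $(\sum_e y_e)^r/r!$ in $\ach(M)$.
\item \cite{OAI} The number of common bases of two matroids $M,M'$ on the same set. This is the degree of $\prod_e(y_e+y_{e'})$ in $\ach(M\oplus (M')^*)$, where $e'$ is the second copy of $e$.
\end{enumerate}
\end{prop}

All three products lie in the subring generated by the $y_e$, whose degrees are weighted counts of bases. A general product of classes $D(z)$ depends on flags of flats. Our goal is to approximate all such products by a single algorithm.

\subsection{Main results}
Matroids are given by independence oracles, and submodular functions by value oracles.

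\begin{restatable}{theorem}{mainthm}\label{main}
Let $M$ be a loopless matroid of rank $d+1$ on $n$ elements. For $i=1,\dots,d$ let
\[ D_i=\sum_k\lambda_{ik}D(z_{ik}), \]
where the $\lambda_{ik}$ are positive integers and the $z_{ik}$ are integer-valued submodular functions with $|z_{ik}|\le R$. There is a randomized algorithm which, given $\varepsilon\in(0,1)$, returns a number $Y$ such that
\[ (1-\varepsilon)\deg(D_1\cdots D_d)\le Y\le(1+\varepsilon)\deg(D_1\cdots D_d) \]
with probability at least $3/4$. Its running time is polynomial in $n$, $R$, $1/\varepsilon$ and the total binary length of the $\lambda_{ik}$.
\end{restatable}

\begin{remark}
The matroid need not be realizable. The classes may all be different, and they need not be ample or of comparable size. The rank function of any matroid on $E$ is an allowed $z_{ik}$, with $R=n$. The dependence on $R$ is polynomial, and we do not know whether it can be made logarithmic. Some positivity assumption is necessary unless $NP=RP$, since arbitrary products of linear forms include permanents of integer matrices, whose nonvanishing is $NP$-hard to decide \cite{Val}.
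\end{remark}

\begin{restatable}{corollary}{augcor}\label{aug}
Theorem \ref{main} also holds in the augmented Chow ring $\ach(M)$, with the classes $D(z)$ replaced by the classes $\sum_F f(E\setminus F)x_F$, where $f$ is the rank function of an integer polymatroid with values at most $R$.
\end{restatable}

Since $y_e=\sum_{F\not\ni e}x_F$ is such a class, this contains all of Proposition \ref{known}, none of which is used in the proof. Here are some products outside the subring generated by the $y_e$.

\begin{restatable}{corollary}{examplecor}\label{examples}
There is an FPRAS for each of the following:
\begin{enumerate}
\item the mixed volume of $n-1$ lattice generalized permutohedra in $\R^n$ with polynomially bounded coordinates, in particular of any $n-1$ matroid base polytopes;
\item each mixed Eulerian number of a matroid, in the sense of \cite{KK};
\item the absolute value of each coefficient of the characteristic polynomial of a matroid, and hence the number of acyclic orientations of a graph and the number of regions of a central rational hyperplane arrangement.
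\end{enumerate}
\end{restatable}

The approximation of mixed volumes was raised in \cite{DGH}, following the volume algorithm of \cite{DFK}, and Gurvits \cite{Gur} achieved a simply exponential factor. For the question on acyclic orientations see \cite{Wel,GJ}, and see \cite{ALO} for obstacles to approaching it through broken circuit complexes.

The central ingredient is Theorem \ref{poincare}. After generic translations, the classes $D_i$ become tropical hypersurfaces that meet the Bergman fan of $M$ in finitely many weighted points. Leaving out one hypersurface gives a tropical curve through these points. We show that an electrical network built on these $d$ curves has spectral gap at least $1$. This is the Hodge index theorem for the direct sum of $M$ with two coloops. The curves may be exponentially larger than the intersection number, but translations of suitable random sizes keep the total conductance small, and those sizes can be learned along the way.

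Several ideas come from earlier work. For the permanent, our network is a weighted form of the graph of perfect and near-perfect matchings of \cite{JS}, and learning weights during annealing is the strategy of \cite{JSV}. Hodge-type inequalities give spectral gaps for bases in \cite{ALOV} and for flags of flats in \cite{LLO}. Our Poincar\'e inequality is a tropical counterpart of the derivation of the Brascamp--Lieb inequality from the Brunn--Minkowski inequality \cite{BL}; compare also \cite{SvH}. Generic liftings and walks along tropical curves are used to enumerate mixed cells in \cite{HS,Mal}.

\section{Preliminaries}

\subsection{Matroids and their Chow rings}
Let $|E|=n$. We identify $N=\R^E/\R(1,\dots,1)$ with $\{v\in\R^E: v_{e_0}=0\}$, with its standard lattice. For $S\subseteq E$, let $\e_S\in N$ be the image of the indicator vector of $S$. We put $\|v\|=\max_e v_e-\min_e v_e$.

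The \emph{Bergman fan} $\Sigma_M$ has a cone spanned by $\e_{F_1},\dots,\e_{F_k}$ for each flag of nonempty proper flats. Thus $v$ lies in its support $|\Sigma_M|$ exactly when every set $\{e:v_e\ge c\}$ is a flat. Such a point has at most $d+1$ distinct coordinates, with equality exactly in the interior of a maximal cone.

The Chow ring of $M$ is the Chow ring of this fan \cite{FY,AHK}. A function $\varphi$ that is linear on each cone has class $\sum_F\varphi(\e_F)x_F$, and the degree of a product of such classes is their tropical intersection number with $\Sigma_M$, all maximal cones having weight one.

\subsection{Tropical intersections and the Hodge index theorem}
We use the calculus of \cite{AR}, with rational coefficients. Let $X$ be a balanced weighted rational polyhedral complex and let $\varphi$ be piecewise affine. The cycle $\varphi\cdot X$ gives a cell $\tau$ of codimension one the weight
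\begin{equation}\label{divisor}
\sum_{\sigma\supset\tau}w(\sigma)\,\partial_{n_\sigma}(\varphi|_\sigma)-\partial_{\sum_\sigma w(\sigma)n_\sigma}(\varphi|_\tau),
\end{equation}
where the $n_\sigma$ are primitive normal vectors. These operations commute and are local. They give zero where $\varphi$ is affine, and they preserve nonnegativity of weights when $\varphi$ is convex.

On a curve $X$, the degree of $\varphi\cdot X$ is the weighted sum of the slopes of $\varphi$ along the unbounded edges. Hence replacing a function $h(v)$ by a translate $h(v+b)$ does not change intersection numbers.

We often use the following \emph{forest rule}. Suppose that near some point $X$ is a linear space of weight one, cut out by equations $v_e=v_f$. Suppose also that each $\varphi_k$ differs from an affine function by $m_k\max(0,v_{e_k}-v_{f_k}-c_k)$. If all the pairs involved form a forest on $E$, then locally $\prod_k\varphi_k\cdot X$ is the set-theoretic intersection, with weight $\prod_k m_k$. This holds because incidence matrices of directed graphs are totally unimodular.

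Call a function on $N$ \emph{conewise linear} if it is continuous and linear, with rational coefficients, on the cones of some complete rational fan. This fan need not be related to $\Sigma_M$.

\begin{prop}[Hodge index theorem]\label{hodge}
Let $M$ be a loopless matroid of rank $k+1\ge3$, and let $\Phi_1,\dots,\Phi_{k-2}$ be convex conewise linear functions. On any finite-dimensional space of conewise linear functions, the form
\[ (H,H')\longmapsto\deg(H\cdot H'\cdot\Phi_1\cdots\Phi_{k-2}\cdot\Sigma_M) \]
has at most one positive eigenvalue.
\end{prop}

Indeed, choose a projective simplicial fan on which all the functions are linear and which contains a subdivision of $\Sigma_M$. The fan $\Sigma_M$ is Lefschetz by \cite{AHK}. By \cite[Theorem 1.6 and Section 5]{ADH}, every quasiprojective simplicial fan with the same support satisfies the mixed Hodge--Riemann relations. The proposition is their degree one case, after passing from strictly convex to convex functions by a limit. See also \cite{Ros}.

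\subsection{Generalized permutohedra}
A submodular function $z$ on $E$ defines the generalized permutohedron
\[ P(z)=\{p\in\R^E: p(S)\le z(S)\text{ for all }S,\ p(E)=z(E)\}. \]
Its support function $h_P(v)=\max_{p\in P}\langle p,v\rangle$ has class $D(z)$, and its edges are parallel to differences of coordinate vectors. For rational generalized permutohedra we write
\[ V_M(P_1,\dots,P_d)=\deg(h_{P_1}\cdots h_{P_d}\cdot\Sigma_M). \]
This is symmetric, linear under Minkowski sums, translation invariant and nonnegative, and it is an integer on lattice polytopes.

Write $P\preceq P'$ if $P$ lies in a translate of $P'$. The function $V_M$ is monotone for $\preceq$ in each argument, because the other arguments cut out a one-dimensional fan with nonnegative weights.

Let $\nabla$ be the negative of the standard simplex in $\R^E$. Its class is $\alpha$, and $V_M(\nabla,\dots,\nabla)=1$ by \cite{AHK}. Let $I_{ef}$ be the segment between the coordinate vectors of $e$ and $f$. Then $I_{ef}\preceq\nabla$.

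Call $P$ \emph{connected on} $S\subseteq E$ if $P\subset\R^S$ and $\dim P=|S|-1\ge1$. Up to translation, $P(z)$ is a sum of connected polytopes $P(z|_S)$, where $S$ runs over the minimal nonempty sets with $z(S)+z(E\setminus S)=z(E)$, omitting singletons. These sets can be found in polynomial time by submodular minimization \cite{Fuj}.

\begin{lemma}\label{basic}
Let $z$ be integer-valued and submodular with $|z|\le R$, and let $P=P(z)$.
\begin{enumerate}
\item We have $P\preceq 2nR\,\nabla$. If $P$ is connected on $S$, then $I_{ef}\preceq nP$ for all distinct $e,f\in S$.
\item Let $\{f_0,\dots,f_d\}$ be a basis of $M$. Any prescribed distinct values of $v_{f_0},\dots,v_{f_d}$, up to a common constant, are attained by exactly one $v\in|\Sigma_M|$. Moreover $V_M(I_{f_0f_1},\dots,I_{f_0f_d})=1$.
\item Fix all but two arguments of $V_M$, and denote the resulting pairing by a dot. Any three generalized permutohedra satisfy $(A\cdot A)(B\cdot C)\le2(A\cdot B)(A\cdot C)$.
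\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first claim follows from $p_e\le R$ and $p(E)\ge-R$ on $P$. For the second, the edge directions of $P$ form a connected graph on $S$. Take a path of length $\ell<n$ from $e$ to $f$. Each of its steps gives a unit segment in $P$, and the Minkowski average of these segments contains a translate of $I_{ef}/\ell$.

(2) The level sets of $v$ must be the closures of the initial segments of the basis, sorted by decreasing value. This determines $v$, and the forest rule gives multiplicity one.

(3) This is the reverse Khovanskii--Teissier inequality, see \cite{LX}. We may assume $A\cdot A>0$. Write $B=bA+B'$ and $C=cA+C'$ with $B',C'$ orthogonal to $A$, so that $b,c\ge0$. By Proposition \ref{hodge} the form is negative semidefinite on $A^\perp$. Since $B\cdot B\ge0$ and $C\cdot C\ge0$, the Cauchy--Schwarz inequality gives $|B'\cdot C'|\le bc\,(A\cdot A)$. Hence $B\cdot C\le2bc\,(A\cdot A)$.
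\end{proof}

\subsection{Notation}
From now on $M$ is loopless of rank $d+1\ge2$. The integer $R\ge1$ bounds all submodular functions that occur. The letters $i,j,k$ index the $d$ factors of a product, and $e,f$ denote elements of $E$.

\section{Construction of the network and proof of the Poincar\'e inequality}

We first translate the tropical hypersurfaces into general position.

\begin{definition}
A \emph{term} $G$ consists of:
\begin{itemize}
\item a polytope $P_G=P(z_G)$, connected on a set $S_G$, with $z_G$ integer-valued and $|z_G|\le R$;
\item a rational \emph{weight} $\lambda_G>0$;
\item a \emph{shift} $b_G\in\Z^{S_G}$.
\end{itemize}
A \emph{system} $\cS$ consists of $d$ disjoint nonempty finite lists $\cG_1,\dots,\cG_d$ of terms. We put
\[ X_i=\sum_{G\in\cG_i}\lambda_GP_G,\qquad \varphi_i(v)=\sum_{G\in\cG_i}\lambda_Gh_{P_G}(v+b_G),\qquad V=V(\cS)=V_M(X_1,\dots,X_d). \]
We only consider systems with $V>0$. The \emph{walls} of $G$ are the hyperplanes $v_e+b_{G,e}=v_f+b_{G,f}$, for distinct $e,f\in S_G$.
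\end{definition}

The function $h_{P_G}(v+b_G)$ is affine away from the walls of $G$. Near a point on exactly one wall of $G$, it differs from an affine function by $m\max(0,v_e+b_{G,e}-v_f-b_{G,f})$. Here $m$ is a second difference of $z_G$, so it is an integer with $0\le m\le4R$. We call $\lambda_Gm$ the \emph{multiplicity} of the wall at that point.

For $v\in N$ and each term $G$, choose a forest on $S_G$ whose components are the level sets of $v+b_G$. Let $\nu(v)$ be the total number of edges of these forests. Choose one more forest on $E$, whose components are the level sets of $v$ itself.

\begin{definition}
The system is \emph{generic} if, for every $v\in N$, the union of all these forests is a forest. Two parallel edges count as a cycle.
\end{definition}

Assume for the rest of this section that the system is generic. For $v\in|\Sigma_M|$ the last forest has at least $n-d-1$ edges, so $\nu(v)\le d$. We call the points of $|\Sigma_M|$ with $\nu=d$ \emph{vertices}. At a vertex the union of the forests is a spanning tree. So there are finitely many vertices, and each is a lattice point in the interior of a maximal cone.

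If a vertex $u$ lies on exactly one wall from each list, its \emph{mass} $\pi(u)$ is the product of the $d$ multiplicities. Otherwise we put $\pi(u)=0$. By the forest rule,
\[ \varphi_1\cdots\varphi_d\cdot\Sigma_M=\sum_u\pi(u)[u],\qquad\text{and so}\qquad \sum_u\pi(u)=V. \]
A vertex of positive mass singles out one term from each list. Applying the last identity to one term per list, we see that a vertex drawn from $\pi/V$ singles out $(G_1,\dots,G_d)$ with probability
\begin{equation}\label{law}
V_M(\lambda_{G_1}P_{G_1},\dots,\lambda_{G_d}P_{G_d})/V.
\end{equation}
This probability does not depend on the shifts.

\begin{definition}
Fix $i$, and select a wall $W_k$ of a term in $\cG_k$ for each $k\ne i$. If $L=|\Sigma_M|\cap\bigcap_{k\ne i}W_k$ is nonempty, we call it a \emph{line of type $i$}. The connected components of $L$ with the vertices removed are its \emph{pieces}. The \emph{weight} $\omega(T)$ of a piece $T$ is the product of the multiplicities of the walls $W_k$ along $T$.
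\end{definition}

A point of $L$ is a vertex exactly when it lies on a wall that was not selected. Hence the multiplicities are constant along a piece, and distinct pieces are disjoint, even when they come from different lines. The forest rule gives
\begin{equation}\label{curve}
\prod_{k\ne i}\varphi_k\cdot\Sigma_M=\sum_{T\text{ of type }i}\omega(T)\,\overline T .
\end{equation}

The next lemma says that $L$ is a tropical line in the sense of \cite{Spe}.

\begin{lemma}\label{lines}
A line $L$ is a tree with at most $n$ unbounded edges. Its edges are parallel to vectors $\e_S$, and its branch points are lattice points. Each wall that was not selected meets $L$ in at most one point.
\end{lemma}
\begin{proof}
By genericity, the selected walls are transversal to every cone of $\Sigma_M$ that meets $L$. Thus $L$, with all weights equal to one, is the product of $\Sigma_M$ with $d-1$ translated support functions of segments. In particular it is balanced. Along an edge of $L$ the union of the forests has two components, $S$ and $E\setminus S$, so the edge is parallel to $\e_S$. At a branch point the union is a spanning tree, so the point is a lattice point.

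By monotonicity, $\deg(h_\nabla\cdot L)\le V_M(\nabla,\dots,\nabla)=1$. Write the directions of the unbounded edges as $\e_{S_1},\e_{S_2},\dots$. This degree is the number of sets $S_a$ containing $e_0$. By balancing, the unbounded edges of each connected component cover all elements of $E$ equally often, and at least once. Hence $L$ is connected and the sets $S_a$ partition $E$.

Since $I_{ef}\preceq\nabla$, each function $v_e-v_f$ takes a generic value at most once on $L$. It is therefore constant on every cycle and monotone on every simple path. The first property shows that $L$ is a tree. By the second, a wall containing two points of $L$ contains the path between them. For a wall that was not selected, this would give infinitely many vertices.
\end{proof}

\begin{definition}
Put $s_i=4R\sum_{G\in\cG_i}\lambda_G\sum_{e\in S_G}|b_{G,e}|$. The \emph{network} of $\cS$ is the following multigraph on the set of vertices. For each piece $T$ of type $i$, any two distinct vertices $u,u'\in\overline T$ are joined by an edge of conductance
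\[ \frac{s_i\,\omega(T)}{\|u-u'\|}. \]
We write $\mathcal C$ for the sum of all conductances. For a function $\psi$ on the vertices, we write $\mathcal E(\psi)$ for the sum over all edges of the conductance times $(\psi(u)-\psi(u'))^2$.
\end{definition}

The points where a line crosses a non-maximal cone of $\Sigma_M$ are not vertices of the network. This matters in Section \ref{algsection}, where we can bound the number of crossings of walls but have no comparable control of these points.

\begin{lemma}\label{local}
The mass of a given vertex, and the edges at it with their conductances, can be computed in polynomial time.
\end{lemma}
\begin{proof}
A vertex lies on at most $\max(d,3)$ lines, and they are read off from the walls through it. By Lemma \ref{lines}, a line $L$ consists of at most $2n$ segments and rays. The hyperplanes $v_e=v_f$ cut these into $O(n^3)$ parts, each contained in a maximal cone of $\Sigma_M$.

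We traverse these parts starting from the given vertex. Every endpoint of a part lies in a cone of codimension one. The adjacent maximal cones correspond to the at most $n$ flats strictly inside an interval of rank two, and we find them with the oracle. In each of them, the direction of $L$ is given by the two components of a forest. Having found $L$, we intersect it with every other wall and evaluate the multiplicities. All coordinates that occur are signed sums of at most $2n$ entries of the shifts.
\end{proof}

We now come to the main result of this section.

\begin{theorem}\label{poincare}
For a generic system and any real function $\psi$ on its vertices,
\[ \sum_u\pi(u)\psi(u)^2-\frac1V\Big(\sum_u\pi(u)\psi(u)\Big)^2\le\mathcal E(\psi). \]
\end{theorem}
\begin{proof}
We may assume that $\psi$ has rational values. Give each piece $T$ its lattice length metric. Extend $\psi$ harmonically to $\overline T$, making it constant along unbounded edges, and zero if $\overline T$ contains no vertex.

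Eliminating the interior nodes of the tree $\overline T$ gives
\[ \int_T(d\psi)^2=\sum_{\{u,u'\}}c_{uu'}\big(\psi(u)-\psi(u')\big)^2 \]
with $c_{uu'}\ge0$, where $u,u'$ run over the vertices in $\overline T$. The coefficient $c_{uu'}$ is at most the effective conductance between $u$ and $u'$, which is the reciprocal of their distance in $\overline T$. That distance is at least $\|u-u'\|$, because $\|\e_S\|=1$. Writing $i(T)$ for the type of $T$, we obtain
\begin{equation}\label{schur}
\sum_Ts_{i(T)}\,\omega(T)\int_T(d\psi)^2\le\mathcal E(\psi).
\end{equation}

\emph{Step 1: a surface.} The Bergman fan of $M\oplus U_{2,2}$ has support $|\Sigma_M|\times\R^2$. Let $\xi_0,\xi_1,\xi_2\in\Z^2$ be the primitive ray generators of the fan of $\mathbb P^2$, so that $\xi_0+\xi_1+\xi_2=0$. Let $\tau$ be the convex function on $\R^2$ that is linear on the cones of this fan and has $\tau(\xi_a)=1$. By \eqref{divisor}, $\tau\cdot\R^2$ consists of the three rays, each with weight $3$. For $(w,\xi)\in N\times\R^2$ put
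\[ \Phi_i(w,\xi)=\sum_{G\in\cG_i}\lambda_Gh_{P_G}\big(w+\tau(\xi)b_G\big)+\frac{s_i}2\,\tau(\xi). \]
Points of $P_G$ have coordinates of absolute value at most $2R$. So as a function of $(w,\tau)$, this expression is convex and its slope in $\tau$ lies in $[0,s_i]$. Therefore $\Phi_i$ is convex. Consider the two-dimensional fan cycle
\[ Z=\Phi_1\cdots\Phi_d\cdot(\Sigma_M\times\R^2). \]

We compute $Z$ near a point with $\xi\ne0$. Put $v=w/\tau(\xi)$, so that $\Phi_i=\tau\cdot(\varphi_i(v)+s_i/2)$. If $\varphi_i$ is affine near $v$, then near our point $\Phi_i$ is the sum of a linear function of $w$ and $a\,\tau(\xi)$, for a constant $a\in[0,s_i]$.

Suppose first that $\xi$ lies inside a two-dimensional cone, where $\tau$ is linear. Then $Z$ vanishes near the point unless $v$ is a vertex of positive mass. In that case the forest rule gives the cone $\{(\tau(\xi)v,\xi)\}$ with weight $\pi(v)$.

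Suppose next that $\xi$ lies on the ray of $\xi_a$ and that $v$ is not a vertex. Then $\nu(v)<d$, so some $\varphi_i$ is affine near $v$. Intersecting with $\Phi_i$ first gives $\Sigma_M\times\R\xi_a$ with weight $3a$, and on this cycle $\tau$ is locally linear. The remaining factors then cut out the cone over the curve \eqref{curve}.

Thus the part of $Z$ with $\xi\ne0$ consists of:
\begin{itemize}
\item for each vertex $u$, the three cones spanned by two of the vectors $(u,\xi_a)$, with weight $\pi(u)$;
\item for each piece $T$ and each $a$, the cone over $\overline T\times\{\xi_a\}$, with weight $3a(T)\omega(T)$, where $0\le a(T)\le s_{i(T)}$.
\end{itemize}

\emph{Step 2: its intersection form.} Define $H_\psi$ on the support of $Z$ by
\[ H_\psi(w,\xi)=\tau(\xi)\,\psi\big(w/\tau(\xi)\big)\ \text{ for }\xi\ne0,\qquad H_\psi(w,0)=0. \]
Since $\psi$ is constant on unbounded edges, $H_\psi$ is continuous and linear on the cones of a subdivision of $Z$. It therefore extends to a conewise linear function on $N\times\R^2$.

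Let $v$ be a vertex or a branch point of a piece. We apply \eqref{divisor} to the ray with primitive generator $(v,\xi_a)$. It has two kinds of normal vectors:
\begin{itemize}
\item $(\delta,0)$ with weight $3a(T)\omega(T)$, for each primitive direction $\delta$ from $v$ into a piece $T$;
\item $(v,\xi_{a'})$ with weight $\pi(v)$, for the two indices $a'\ne a$, where $\pi(v)=0$ if $v$ is not a vertex.
\end{itemize}
By balancing, the weighted sum of these vectors is a multiple of $(v,\xi_a)$. Its second component is $-\pi(v)\xi_a$, so the sum equals $-\pi(v)(v,\xi_a)$. The weight of $H_\psi\cdot Z$ on this ray is therefore
\[ 3\sum_\delta a(T)\omega(T)\,\partial_\delta\psi(v)+2\pi(v)\psi(v)+\pi(v)\psi(v). \]
Let $\psi'$ be another function of the same kind. The function $H_{\psi'}$ vanishes on the rays with $\xi=0$. Summing over $v$ and the three values of $a$, and integrating by parts, we get
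\[ \frac19\deg(H_{\psi'}\cdot H_\psi\cdot Z)=\sum_u\pi(u)\psi(u)\psi'(u)-\sum_Ta(T)\omega(T)\int_Td\psi\,d\psi'. \]

Denote this form by $Q(\psi,\psi')$. For the constant function $1$ we have $Q(1,1)=V>0$ and $Q(\psi,1)=\sum_u\pi(u)\psi(u)$. Proposition \ref{hodge} for $M\oplus U_{2,2}$ gives $Q(\psi,\psi)\le Q(\psi,1)^2/V$. The theorem now follows from $a(T)\le s_{i(T)}$ and \eqref{schur}.
\end{proof}

\section{Random shifts and the approximation algorithm}\label{algsection}

We first turn Theorem \ref{poincare} into a sampler whose cost is proportional to $\mathcal C/V$. We then bound this ratio for random shifts, and finally choose the sizes of the shifts.

Let $c(u)$ be the total conductance at a vertex $u$. In one step, the \emph{walk} at $u$ stays in place and \emph{rings} with probability $\pi(u)/(\pi(u)+c(u))$. Otherwise it moves along an edge chosen in proportion to its conductance.

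\begin{lemma}\label{walk}
Start the walk on a generic system from a law that is pointwise at most $5\pi/V$. Then its position at the $m$-th ring is within total variation distance $5\cdot2^{-m}$ of $\pi/V$. The expected number of steps until that ring is at most $5m(1+2\mathcal C/V)$.
\end{lemma}
\begin{proof}
Discard the edges of conductance zero and the components of the network that carry no mass. Let $\Pi$ be the diagonal matrix of masses, and let $A$ be the sum of $\Pi$ and the Laplacian of the network. Then $A$ is positive definite and $A1=\pi$.

The transition operator from one ring to the next is $K=A^{-1}\Pi$. It is self-adjoint on $L^2(\pi)$ and fixes the constants. If $\chi$ has mean zero, then so does $\psi=K\chi$, and Theorem \ref{poincare} gives
\[ \langle\psi,\chi\rangle_\pi=\psi^{\mathsf T}A\psi=\mathcal E(\psi)+\|\psi\|_\pi^2\ge2\|\psi\|_\pi^2 . \]
Thus $\|K\chi\|_\pi\le\frac12\|\chi\|_\pi$, which proves the first claim.

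Starting from $u$, the expected number of steps taken at $u'$, up to and including the first ring, is $A^{-1}(u,u')(\pi(u')+c(u'))$. Its average over $u$ drawn from $\pi/V$ is $(\pi(u')+c(u'))/V$. Summing over $u'$ gives at most $1+2\mathcal C/V$. The second claim follows, since the bound $5\pi/V$ persists from ring to ring.
\end{proof}

\begin{definition}
In a \emph{random system}, each term $G$ has a positive integer \emph{range} $\rho_G$, and its shift is
\[ b_G=\sum_{A\subseteq S_G,\ |A|\in\{1,2\}}U_{G,A}\,1_A, \]
where the $U_{G,A}$ are independent and uniform on $\{1,\dots,\rho_G\}$.

Let $\sigma_i^+$ and $\sigma_i^-$ be the largest and smallest values of $\lambda_G\rho_G$ for $G\in\cG_i$. Let $V_{ij}$ be obtained from $V_M(X_1,\dots,X_d)$ by replacing $X_i$ with $X_j$, so that $V_{ii}=V$. The \emph{imbalance} of the system is
\[ \kappa=\max_{i,j}\frac{\sigma_i^+}{\sigma_j^-}\cdot\frac{V_{ij}}V . \]
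\end{definition}

\begin{prop}\label{conductance}
Consider a random system with at most $g$ terms, whose ranges lie between $\rho_{\min}$ and $\rho_{\max}$. It fails to be generic with probability at most $3^{gn}/\rho_{\min}$. Moreover, setting $\mathcal C=0$ for non-generic shifts,
\[ \mathbb E[\mathcal C]\le128\,g^5n^{14}R^3(1+\ln\rho_{\max})\,\kappa V. \]
\end{prop}
\begin{proof}
Suppose that the union of the forests at some point contains a cycle. Summing the equations around the cycle gives a linear relation among the $b_{G,e}$ with coefficients in $\{0,\pm1\}$. The relation is nontrivial, because the cycle does not lie in a single forest. If $b_{G,e}$ occurs in it, then at most one value of $U_{G,\{e\}}$ satisfies it, given the other variables. There are at most $3^{gn}$ such relations, which proves the first claim.

Now consider an edge $\{u,u'\}$ coming from a piece $T$ of a line $L$ of type $i$. Let $W_k$ be the selected walls of $L$, belonging to terms $G_k$. Choose walls $W\ni u$ and $W'\ni u'$ that were not selected, belonging to terms $G\in\cG_j$ and $G'\in\cG_{j'}$. Name the endpoints so that $\rho_G\le\rho_{G'}$, and put $J=\{j,j'\}\setminus\{i\}$.

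The \emph{label} of the edge is $(i,W,W',(W_k)_{k\in J})$, where a wall is recorded by its term and its pair of elements. There are at most $n(gn^2)^4$ labels. We fix a label that occurs for some generic shifts and bound its expected contribution.

Define the zero-dimensional cycle
\[ Y=W\cdot\prod_{k\in J}W_k\cdot\prod_{k\notin J\cup\{i\}}\varphi_k\cdot\Sigma_M, \]
where a wall stands for the corresponding translated support function of a segment. This cycle has nonnegative weights, and its degree does not depend on the shifts. By Lemma \ref{basic}(1),
\begin{equation}\label{degY}
\lambda_G\prod_{k\in J}\lambda_{G_k}\cdot\deg Y\le n^3V_{ij}.
\end{equation}

For $k\notin J\cup\{i\}$, the wall $W_k$ is the only wall from $\cG_k$ through $u$. The forest rule therefore gives
\[ \omega(T)\le(4R)^2\prod_{k\in J}\lambda_{G_k}\cdot Y(u). \]
It also follows that the label and $u$ determine $L$. They then determine $u'=L\cap W'$, and the piece $T$ between $u$ and $u'$.

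Let $y(v)=v_e+b_{G',e}-v_f-b_{G',f}$ be the equation of $W'$. By Lemma \ref{lines}, $y(u)$ is a nonzero integer, and $\|u-u'\|\ge|y(u)|$. So the total conductance with our label is at most
\begin{equation}\label{labelbound}
s_i\,(4R)^2\prod_{k\in J}\lambda_{G_k}\sum_{u\,:\,y(u)\in\Z\setminus\{0\}}\frac{Y(u)}{|y(u)|}.
\end{equation}

The shift $b_{G'}$ enters $Y$ only through those of the walls $W$ and $(W_k)_{k\in J}$ that belong to $G'$. There are at most two of them, and we regard them as edges of a graph on $S_{G'}$. These walls contain $u$ while $W'$ does not, so $e$ and $f$ lie in different components of this graph. One of those two components, say $A$, has at most two elements.

Varying $U_{G',A}$ leaves $Y$ unchanged and translates $y$ by the same amount, up to sign. Averaging over this one variable bounds the last sum in \eqref{labelbound} by
\[ \deg Y\cdot\frac{2(1+\ln\rho_{G'})}{\rho_{G'}}\le\deg Y\cdot\frac{2(1+\ln\rho_{\max})\lambda_G}{\sigma_j^-}, \]
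where we used $\rho_{G'}\ge\rho_G\ge\sigma_j^-/\lambda_G$.

Finally, $s_i\le4Rgn^2\sigma_i^+$ for all values of the shifts. Together with \eqref{degY}, this bounds the expected contribution of one label by $128\,gn^5R^3(1+\ln\rho_{\max})\kappa V$. Summing over the labels completes the proof.
\end{proof}

Lemma \ref{walk} needs a good starting law. We obtain one by changing the lists one at a time.

\begin{definition}
A \emph{schedule} is a sequence $\cS_0,\dots,\cS_\ell$ of random systems, with $\ell\ge1$, such that:
\begin{itemize}
\item for some basis $\{f_0,\dots,f_d\}$, the $k$-th list of $\cS_0$ is a single term with polytope $I_{f_0f_k}$;
\item $\cS_a$ arises from $\cS_{a-1}$ by replacing one list with a list of new terms, and
\[ \tfrac14\le V(\cS_a)/V(\cS_{a-1})\le4. \]
\end{itemize}
We write $\cS_a^+$ for the system that has the union of the old and the new list in that position.
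\end{definition}

\begin{prop}\label{sampler}
Let $\delta\in(0,1)$. Suppose that each $\cS_a^+$ has at most $g$ terms and imbalance at most $\kappa$, and that all ranges are at least $3^{gn}\ell/\delta$. Then one can sample within total variation distance $6\delta$ of the law \eqref{law} of $\cS_\ell$. The running time is polynomial in $n,g,R,\ell,\kappa,1/\delta$ and the binary lengths of the weights and ranges.
\end{prop}
\begin{proof}
Draw all shifts at the start. By Proposition \ref{conductance} and Markov's inequality, with probability at least $1-2\delta$ every $\cS_a^+$ is generic and satisfies
\[ \mathcal C/V\le C_0:=128\,g^5n^{14}R^3(1+\ln\rho_{\max})\,\kappa\ell/\delta . \]
Fix such shifts. By Lemma \ref{basic}(2), the system $\cS_0$ has a single vertex of positive mass, which we can compute.

By genericity, the vertices of positive mass of $\cS_a^+$ are those of $\cS_{a-1}$ together with those of $\cS_a$. The two groups are disjoint and keep their masses. Each group carries at least a fifth of the total mass.

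A \emph{trial} at stage $a$ starts from a vertex of $\cS_{a-1}$ and runs the walk on $\cS_a^+$ for $m$ rings. If it ends at a vertex of $\cS_a$, we pass to the next stage. Otherwise we start another trial from where it ended.

Consider the idealized process in which the endpoint of each trial has exactly the law $\pi/V$ of $\cS_a^+$. There, every trial starts from the exact law of $\cS_{a-1}$, which is at most $5\pi/V$. Each trial succeeds with probability at least $1/5$, and a success produces the exact law of $\cS_a$. Put $m'=\lceil5\ln(\ell/\delta)\rceil$. With probability at least $1-\delta$, no stage needs more than $m'$ trials.

Take $m=\lceil\log_2(5\ell m'/\delta)\rceil$. By Lemma \ref{walk}, the actual and idealized processes can be coupled over these at most $\ell m'$ trials with total error $\delta$. We abort a trial after $5m(1+2C_0)\ell m'/\delta$ steps. By the same lemma and Markov's inequality, this costs another $\delta$.

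Each step takes polynomial time by Lemma \ref{local}. Simulating the rational transition probabilities with fair coins costs a final $\delta$. If the procedure aborts, exceeds $m'$ trials at some stage, or meets a failure of genericity, it returns an arbitrary tuple. Otherwise it returns the terms singled out by the last vertex.
\end{proof}

It remains to find a schedule of small imbalance. Let $Q_1,\dots,Q_d$ be generalized permutohedra. For $t\in\mathbb Q_{>0}^d$ put $X_i=Q_i+t_i\nabla$, and
\[ V(t)=V_M(X_1,\dots,X_d),\qquad p_i(t)=\frac{t_i}{V(t)}\frac{\partial V}{\partial t_i}(t). \]
When $t_i\nabla$ is one term of the $i$-th list, $p_i(t)$ is the probability under \eqref{law} that this term is singled out. In particular it can be estimated by sampling.

\begin{lemma}\label{balance}
For all $i,j$ we have $\dfrac{t_i}{t_j}\cdot\dfrac{V_{ij}}{V(t)}\le\dfrac2{p_j(t)}$.
\end{lemma}
\begin{proof}
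This is clear for $i=j$. Otherwise fix the arguments $X_k$ with $k\ne i,j$, and apply Lemma \ref{basic}(3) to $A=X_j$, $B=X_i$ and $C=\nabla$. We have
\[ A\cdot A=V_{ij},\qquad B\cdot C=p_jV/t_j,\qquad A\cdot B=V,\qquad A\cdot C=p_iV/t_i. \]
So the left-hand side of the lemma is at most $2p_i/p_j\le2/p_j$.
\end{proof}

\mainthm*

\begin{proof}[Proof of Theorem \ref{main}]
Let $Q_i=\sum_k\lambda_{ik}P(z_{ik})$, written as a weighted sum of connected polytopes. We must approximate the integer $V(0)=V_M(Q_1,\dots,Q_d)$.

Put $t_*=2nRd\sum_{i,k}\lambda_{ik}$, so that $Q_i\preceq(t_*/d)\nabla$ by Lemma \ref{basic}(1). We start from $t=(t_*,\dots,t_*)$. At this point
\[ t_*^d\le V(t)\le(1+1/d)^dt_*^d\le3t_*^d. \]
So the probability $q_0=t_*^d/V(t)$ that all $d$ terms $t_i\nabla$ are singled out is at least $1/3$.

\emph{The algorithm.} Put $\theta=1/(40d)$. We perform at most $r_*=\lceil20d(2+d\ln t_*)\rceil+1$ rounds. Each round has two parts.
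\begin{enumerate}
\item Estimate all $p_i(t)$. If every estimate is at most $1/(4d)$, stop. Otherwise halve $t_i$ for one index $i$ whose estimate is larger.
\item For $k=1,\dots,d$ in turn, estimate $p_k(t)$, and multiply $t_k$ by $4$ if the estimate is less than $\theta$.
\end{enumerate}
If we have not stopped after $r_*$ rounds, we return $0$.

The function $V$ is affine in each $t_i$. Hence multiplying $t_i$ by $c$ multiplies $V$ by $1+(c-1)p_i$. If we stop at $t$, let $q_1=V(0)/V(t)$, which is the probability that none of the terms $t_i\nabla$ is singled out. Then
\begin{equation}\label{telescope}
V(0)=t_*^d\cdot\frac{q_1}{q_0}\cdot\prod\big(1+(c-1)p_i\big),
\end{equation}
where the product runs over all the changes that were made. We return this expression with each probability replaced by its estimate.

Let $\ell_*=d+(d+1)r_*$. Assume for now that all estimates have additive error at most
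\[ \eta=\min\big(\theta/10,\ \varepsilon/(100(\ell_*+2))\big). \]

\emph{All $p_k$ stay at least $\theta/5$.} We show by induction that $p_k\ge\theta/2$ at the start of each round. This holds initially, since $p_k\ge q_0$. Halving one $t_i$ does not increase $V$, and it divides each $t_k\,\partial V/\partial t_k$ by at most $2$. So $p_k\ge\theta/4$ after part (1).

Each change in part (2) multiplies $V$ by at most $1+3.3\theta$. Together they multiply it by at most $(1+3.3\theta)^d<1.1$, and none of them decreases any $t_k\,\partial V/\partial t_k$. Hence $p_k\ge\theta/5$ throughout.

If $t_k$ is left alone, then $p_k\ge0.9\theta$ at its turn, so $p_k\ge0.9\theta/1.1$ at the end of the round. If $t_k$ is multiplied by $4$, then $p_k\ge\theta/1.1$ at the end. Both bounds exceed $\theta/2$.

\emph{The algorithm stops exactly when $V(0)>0$.} If it stops, then every $p_i\le1/(2d)$. The union bound then gives $q_1\ge1/2$, so $V(0)>0$.

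Conversely, suppose that $V(0)>0$, and consider
\[ \Psi(t)=\ln V(t)-\frac1{16d}\sum_i\ln t_i. \]
By Lemma \ref{basic}(1), replacing one $Q_i$ by $\nabla$ in $V(0)$ gives a positive integer. Hence $V(t)\ge\max(1,t_1,\dots,t_d)$, and so $\Psi\ge0$. Initially $\Psi\le2+d\ln t_*$.

A halving happens only when $p_i\ge1/(5d)$. It changes $\Psi$ by at most
\[ -\frac1{10d}+\frac{\ln2}{16d}\le-\frac1{20d}. \]
A multiplication by $4$ changes $\Psi$ by at most $3.3\theta-(\ln4)/(16d)<0$. So the algorithm stops within $r_*$ rounds.

When it stops, \eqref{telescope} has at most $\ell_*+2$ estimated factors. Each is at least $1/3$ and has additive error at most $3\eta$. The relative error of the output is therefore at most $\varepsilon$.

\emph{The estimates.} We describe a schedule that ends at the current value of $t$. To $t$ we associate the random system whose $i$-th list consists of the connected summands of $Q_i$ and the term $t_i\nabla$. A term $G$ of this list receives the range
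\[ \rho_G=\lceil2^Bt_i/\lambda_G\rceil, \]
where $B$ is a large integer. Once $2^Bt_i/\lambda_G\ge1$, we have $2^Bt_i\le\lambda_G\rho_G\le2^{B+1}t_i$.

The schedule starts with the terms $t_*I_{f_0f_k}$, of range $2^B$. In its first $d$ stages it replaces them, one at a time, by the lists for $t=(t_*,\dots,t_*)$. During these stages the $k$-th polytope lies between $t_*I_{f_0f_k}$ and $(1+1/d)t_*\nabla$ in the order $\preceq$. So $t_*^d\le V\le3t_*^d$ for each of these systems, and $V_{ij}\le12t_*^d$ for each $\cS_a^+$. The imbalance is therefore bounded by an absolute constant.

After that, the schedule has one stage for each change made to $t$ so far. Such a change multiplies $V$ by a number in $[1/2,4]$. In the corresponding system $\cS_a^+$, one polytope $X_k$ is replaced by a polytope between $X_k$ and $5X_k$. This does not decrease $V$, and it multiplies each $V_{ij}$ by at most $25$. In terms of the value of $t$ before the change, $\sigma_i^+\le2^{B+3}t_i$ and $\sigma_j^-\ge2^{B-1}t_j$. By Lemma \ref{balance} and the bound $p_j\ge\theta/5$, the imbalance is $O(d)$.

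The schedule has length at most $\ell_*$, and $2^{-\ell_*}\le t_i/t_*\le4^{\ell_*}$. Hence a polynomially bounded $B$ makes all ranges large enough for Proposition \ref{sampler} with $\delta=\eta/12$.

Each of $p_i$, $q_0$ and $q_1$ is the probability of an event under the law \eqref{law}. We estimate it by averaging independent runs of the sampler. The algorithm needs at most $N_*=2dr_*+2$ estimates. Given that all earlier estimates were accurate, Hoeffding's inequality shows that $O(\eta^{-2}\log N_*)$ runs make the next one accurate with probability at least $1-1/(4N_*)$. So all estimates are accurate with probability at least $3/4$. The sampler aborts after polynomially many steps in every case, so the total running time is polynomial.
\end{proof}

\augcor*

\begin{proof}[Proof of Corollary \ref{aug}]
Let $\widehat M$ be the free coextension of $M$ by a new element $0$. Its flats are the independent sets of $M$ and the sets $F\cup\{0\}$, for $F$ a flat of $M$. An oracle for $M$ gives an oracle for $\widehat M$.

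Take $e_0=0$. Then $\Sigma_{\widehat M}$ is a subdivision of the augmented Bergman fan of $M$, whose Chow ring is $\ach(M)$; see \cite{ssd,EHL}. Both fans have weights one, so they give the same intersection numbers.

For a polymatroid rank function $f$ and $S\subseteq E$, put $z(S)=0$ and $z(S\cup\{0\})=f(E\setminus S)$. This function is submodular, because $f$ is submodular and increasing. The class $D(z)$ is the pullback of $\sum_Ff(E\setminus F)x_F$. Now apply Theorem \ref{main} to $\widehat M$.
\end{proof}

\examplecor*

\begin{proof}[Proof of Corollary \ref{examples}]
(1) For the Boolean matroid, $|\Sigma_M|=N$, and $V_M$ is the lattice-normalized mixed volume.

(2) By definition, these numbers are the degrees of products of hypersimplex classes. Those classes come from the functions $z(S)=\min(|S|,k)$.

(3) The classes $\alpha$ and $\beta=\sum_{F\not\ni e_0}x_F$ come from the polytopes $\nabla$ and $-\nabla$. By \cite{HK,AHK}, the numbers $\deg(\alpha^{d-k}\beta^k)$ are the absolute values of the coefficients of $\chi_M(q)/(q-1)$. The absolute value of each coefficient of $\chi_M$ is a sum of at most two of them. The sum $|\chi_M(-1)|$ of these absolute values counts acyclic orientations \cite{Sta} and regions \cite{Zas}.
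\end{proof}

\end{document}
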